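\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools,booktabs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}[Th]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\mmf}{\mathit{mmf}^{\,\R}}
\newcommand{\MMF}{\mathit{MMF}^{\,\R}}
\newcommand{\ko}{\mathit{ko}}
\newcommand{\KO}{\mathit{KO}}
\newcommand{\MGL}{\mathit{MGL}}
\newcommand{\BPGL}{\mathit{BPGL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Spec}{\operatorname{Spec}}
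\newcommand{\LK}{L_{K(1)}}
\newcommand{\e}{\varepsilon}

\title{$\R$-motivic modular forms and equivariant elliptic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at the prime $2$, periodic $\R$-motivic modular forms realize to the genuine $C_2$-equivariant $\TMF$ of Lurie and Gepner--Meier. The two theories agree on every smooth real variety in an explicit range of degrees. This determines a half-plane of the homotopy groups of periodic $\R$-motivic modular forms. The connective theory that we use has cohomology $\A//\A(2)$. Its real points form a spectrum of modular forms of level $2$, in which $\tau^8$ is an Eisenstein series. We deduce that the cofiber of $\tau^8$ has real points $\ko$ and that its modules have no algebraic model.
\end{abstract}

\maketitle

\section{Introduction}

This article identifies the theory that the cohomology of $\R$-motivic $\A(2)$ approximates. Emming \cite{Emm} computed that cohomology as the Adams $E_2$-page of a hypothetical $\R$-motivic modular forms spectrum. He asks for such a spectrum, and for a description of its cofiber of $\tau^8$ \cite[Problems 1.1 and 1.3]{Emm}. The eventual goal is its homotopy. The $E_2$-page has $56$ indecomposables, and the computation in \cite{Emm} stops at the $d_2$-differentials on them.

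We reach the homotopy groups by a different route. The complex points of a real variety carry an action of $C_2$. There is also a genuine $C_2$-spectrum $\TMF_{C_2}$, built from the $2$-torsion of the universal elliptic curve \cite{GM}. Its definition involves neither motivic homotopy theory nor the Steenrod algebra. Nevertheless, it is the realization of $\R$-motivic modular forms. Throughout, $\tmf$, $\TMF$, $\TMF_{C_2}$, $\ko$ and $\KO$ are completed at $2$, and $\sigma$ is the sign representation.

\begin{Th}\label{main}
There are an $E_\infty$-ring $\mmf$ in $\SH(\R)$ with mod $2$ cohomology $\A//\A(2)$ and a class $D\in\pi_{192,96}\mmf$ such that $\MMF=\mmf[D^{-1}]^\wedge_2$ has the following properties.
\begin{enumerate}[label=\rm(\arabic*)]
\item The $2$-completed $C_2$-equivariant Betti realization of $\MMF$ is equivalent to $\TMF_{C_2}$ as an $E_\infty$-ring.
\item For a smooth real variety $X$ of dimension $d$, realization
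\[(\MMF)^{p,q}(X)\longrightarrow \TMF_{C_2}^{\,(p-q)+q\sigma}(X(\C))\]
is an isomorphism when $p\le 2q-d$. For $X=\Spec\R$ it is an isomorphism when $p\le 2q+2$.
\end{enumerate}
\end{Th}

The spectrum $\mmf$ is complete, so the Adams spectral sequence with Emming's $E_2$-page abuts to its homotopy groups. Theorem \ref{comparison} is the connective version of part (2).

The $RO(C_2)$-graded coefficients of $\TMF_{C_2}$ are $8$-periodic in the multiple of $\sigma$. Lin, Tominaga and Yamashita \cite{LTY} describe the eight resulting $\TMF$-modules by explicit cell diagrams. Chua \cite{Chu} had computed the untwisted one, together with its homotopy groups.

\begin{Cor}\label{groups}
If $s-2w\ge-2$, then $\pi_{s,w}\MMF\cong\pi_{s-w}(\Sigma^{-w\sigma}\TMF_{C_2})^{C_2}$. If moreover $8$ divides $w$, this group is
\[\pi_s\TMF\oplus\pi_s\TMF\oplus\pi_s\bigl(\TMF\otimes(S^{-8}\cup_\nu e^{-4}\cup_\eta e^{-2}\cup_2e^{-1})\bigr).\]
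\end{Cor}

\subsection{Real points and the cofiber of \texorpdfstring{$\tau^8$}{tau8}}
Inverting $\rho$ turns the cohomology of $\A(2)$ into that of classical $\A(1)$ with $\tau^8$ adjoined \cite[Proposition 3.3]{Emm}. We give this calculation a modular meaning. Put
\[c=E_4(q^2),\qquad \e=\frac{E_4(q)-E_4(q^2)}{240}=q+8q^2+28q^3+\cdots .\]
These generate the ring of modular forms for $\Gamma_0(2)$ of weight divisible by $4$.

\begin{Th}\label{real}
The $2$-completed real realization of $\mmf$ is an $E_\infty$-ring $F$ with
\[F\simeq\bigoplus_{i\ge0}\Sigma^{8i}\ko\quad\text{as a spectrum},\qquad \pi_{8*}F=\Z_2[c,\e].\]
There is a class $\tau^8\in\pi_{0,-8}\mmf$, detected by $\tau^8$, whose real realization is $\e$.
\end{Th}

So on real points $\tau^8$ is an equation for a cusp of $X_0(2)$.

\begin{Th}\label{cofiber}
The $2$-completed real realization of $\mmf/\tau^8$ is $\ko$. Moreover:
\begin{enumerate}[label=\rm(\arabic*)]
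\item $\pi_{s,w}(\mmf/\tau^8)\cong\pi_{s-w}\ko$ when $s-2w\ge14$.
\item The spectrum $\mmf/\tau^8$ is not in the localizing subcategory generated by modules over the constant spectrum $H\Z$. There is no $E_1$-ring structure on it whose $\infty$-category of modules is $\Z$-linear.
\end{enumerate}
\end{Th}

Part (2) answers the last question of \cite[Problem 1.3]{Emm} in the negative. Over $\C$, in contrast, a cofiber of $\tau^8$ is a finite extension of cofibers of $\tau$, and these are algebraic \cite{GWX}.

\subsection{Earlier work}
The $\C$-motivic modular forms spectrum is due to \cite{GIKR}. Ricka's preprint \cite{Ric} proposes to obtain $C_2$-equivariant and $\R$-motivic versions from the Tate square and the splitting of $\tmf^{tC_2}$ in \cite{BR}. We use the same two ingredients. What we add is that the geometric fixed points can be cut out of the Tate spectrum by a modular curve. This supplies both the $E_\infty$-structure and the map to $\TMF_{C_2}$.

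Chua \cite{Chu} studied a hypothetical connective equivariant $\tmf$. Under certain assumptions he found that inverting $\Delta$ in its fixed points gives the dual of $\TMF^{C_2}$. This is consistent with Theorem \ref{main}, since $\TMF^{C_2}$ is self-dual by tempered ambidexterity \cite{Lur3}.

We pass from equivariant to motivic spectra by a connective cover for a cellular form of the Chow $t$-structure. This follows ideas of \cite{Pst,BKWX} and is close to the Galois reconstruction of \cite{BHS}. Theorem \ref{main}(2) is an elliptic counterpart of the comparison between Hermitian $K$-theory and equivariant $\KO$-theory due to Karoubi, Schlichting and Weibel \cite{KSW}. For the sphere, the comparison on coefficients is in \cite{BGI}. The spectrum $F$ has the same additive form as the $2$-local connective theory of Kreck and Stolz \cite{KS}.

\subsection{Outline}
Section \ref{notation} fixes notation and recalls the standard inputs. In section \ref{level} we construct $F$. In section \ref{equivariant} we glue it to $\tmf$ and obtain a connective model of $\TMF_{C_2}$. Section \ref{motivic} lifts this model to $\SH(\R)$. Section \ref{realization} proves Theorems \ref{main} and \ref{real}, and section \ref{last} treats the cofiber of $\tau^8$.

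\subsection{Future directions}
We do not determine individual Adams differentials, and our comparison covers only a half-plane.

\begin{Prob}
Compute $\pi_{s,w}\mmf$ for $s-2w\le-4$. This region contains the powers of the class $g$ of \cite{Emm}.
\end{Prob}

\section{Notation}\label{notation}

A bidegree $(s,w)$ has \emph{coweight} $s-w$ and \emph{Chow degree} $s-2w$. Let $B\colon\SH(\R)\to\mathrm{Sp}^{C_2}$ be Betti realization and $B_*$ its right adjoint. The source has compact dualizable generators, so $B_*$ preserves colimits and $Y\otimes B_*Z\simeq B_*(BY\otimes Z)$. For a $C_2$-spectrum $Z$ we put
\[\pi_{s,w}Z=\pi_{s,w}B_*Z=\pi^{C_2}_{(s-w)+w\sigma}Z.\]

Write $\Phi$ for geometric fixed points and $\iota$ for its right adjoint. If $E$ is a spectrum, $E^h$ is the Borel complete $C_2$-spectrum with trivial action, so that $\Phi E^h=E^{tC_2}$. A $C_2$-spectrum is \emph{connective} if its underlying spectrum and its geometric fixed points are. The real realization of $Y\in\SH(\R)$ is $\Phi BY$. By Bachmann's theorem \cite{Bac}, the $Y[\rho^{-1}]$-cohomology of a smooth $X$ is the $\Phi BY$-cohomology of $X(\R)$.

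Let $H$ be mod $2$ motivic cohomology, with coefficients $\M_2=\F_2[\rho,\tau]$. Then $H'=BH$ is Bredon cohomology \cite{HO}, and $\Phi H'$ is the connective cover of $H\F_2^{tC_2}$. The coefficient ring $\M'$ of $H'$ is the sum of $\M_2$, which lies in Chow degrees $\ge0$, and an ideal lying in Chow degrees $\le-4$. See \cite{GHIR}.

As in \cite{Emm}, $\A$ is the dual Steenrod algebra, with generators $\xi_i,\tau_i$, and $\A(2)$ is its quotient dual to the subalgebra generated by $\Sq^1,\Sq^2,\Sq^4$. The equivariant dual Steenrod algebra is $\M'\otimes_{\M_2}\A$. Let $Q=\A\,\square_{\A(2)}\M_2$ be the dual of $\A//\A(2)$. It is a free summand of $\A$, with a basis in the bidegrees of the monomials in $\F_2[\xi_1^4,\xi_2^2,\xi_3,\dots]\otimes\Lambda(\tau_3,\tau_4,\dots)$. The ideal $I=(\rho,\tau)$ is invariant.

Finally, $v\colon\Sigma^8S/2\to S/2$ is the Adams self-map, so $\LK E/2=(E/2)[v^{-1}]$. We choose $c_4\in\pi_8\tmf$ so that it reduces to the image of $v$ in $\pi_8(\tmf/2)$.

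\section{Modular forms of level two}\label{level}

\subsection{The geometric fixed points of \texorpdfstring{$\TMF_{C_2}$}{TMF}}
Let $\mathcal E\to\mathcal M$ be the universal oriented elliptic curve \cite{Lur2}, with identity section $e$. We recall some facts from \cite{GM,GLP}. The spectrum $\TMF_{C_2}$ is an $E_\infty$-algebra over $\TMF$, and its Borel completion is $\TMF^h$. Before $2$-completion, its fixed points after tensoring with $S^{2n\sigma}$ are $\Gamma(\mathcal E[2],\mathcal O(ne))$. Borel completion is restriction to the formal group.

Taking the colimit over $n$ localizes away from $e$. Hence
\[R:=(\Phi\TMF_{C_2})^\wedge_2=\Gamma(\mathcal Y,\mathcal O)^\wedge_2,\qquad \mathcal Y=\mathcal E[2]\smallsetminus e.\]

Over $\mathcal Y$ we have an oriented curve $E$ and a homomorphism $\Z/2\to E$ whose generator $P$ is nowhere zero. The action of $\Z/2$ is free, so $E\to E'=E/\langle P\rangle$ is an \'etale isogeny of strict spectral elliptic curves. It identifies the formal groups, so $E'$ is oriented. Classifying $E'$ gives an $E_\infty$-map $\varphi\colon\TMF\to R$, different from the unit.

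\begin{Lemma}\label{isogeny}
The map $\varphi$ induces an equivalence $\LK\TMF\simeq R$. Use it to assign $q$-expansions to elements of $\pi_{8k}R$. Then the unit $\TMF\to R$ sends a modular form $f$ to the element with expansion $f(q^2)$.
\end{Lemma}

\begin{proof}
In characteristic $2$, the existence of $P$ forces $E$ to be ordinary, and $E\to E'$ is the Verschiebung of $E'$. Conversely, the Verschiebung of an ordinary curve has an \'etale kernel with a unique nonzero section. So $(E,P)\mapsto E'$ identifies $\mathcal Y_{\F_2}$ with the ordinary locus of $\mathcal M_{\F_2}$. It also identifies the Hodge bundles. Both stacks are flat over $\Z$, so $\varphi$ identifies the homotopy sheaves of $\mathcal O/2$ on these loci. Therefore $R/2\simeq(\TMF/2)[c_4^{-1}]=\LK\TMF/2$.

The curve $E'=\mathrm{Tate}(q)$ corresponds to $E=\mathrm{Tate}(q^2)$ and $P=q$, compatibly with the canonical differentials. This gives the second claim.
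\end{proof}

Let $L=\LK\tmf$, mapping to $R$ by $\varphi$. Recall from \cite{Beh} that $\pi_*L=\KO_*[j^{-1}]^\wedge_2$ and $\pi_*\LK\TMF=\KO_*[j^{\pm1}]^\wedge_2$. Thus $\pi_{8k}L$ consists of the elements of $\pi_{8k}R$ with expansion in $\Z_2[[q]]$. In particular $c$ and $\e$ lie in $\pi_8L$, and $c$ is the image of $c_4$ under the unit of $R$. As power series mod $2$ we have $c\equiv1$ and $\e\equiv\sum_{n>0\text{ odd}}q^{n^2}\equiv j^{-1}$. Therefore
\begin{equation}\label{Lmod2}
\pi_{8k}L/2=c^k\,\F_2[\e/c],\qquad \pi_{8k}R/2=c^k\,\F_2[(\e/c)^{\pm1}].
\end{equation}

\subsection{The Tate spectrum}
Put $T=\tmf^{tC_2}$. By \cite[Theorem 1.1]{BR} there is an equivalence of spectra
\begin{equation}\label{split}
T\simeq\prod_{i\in\Z}\Sigma^{8i}\ko.
\end{equation}
We write $T=T_-\oplus T_+$, where $T_+$ consists of the factors with $i\ge0$. The $K(1)$-localizations of $T$ and $T_\pm$ have homotopy groups $\KO_*\otimes N$ with $N$ torsion free and $2$-complete. The group $\pi_{8k}T$ injects into $\pi_{8k}\LK T$.

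The representation $8\sigma$ is string. So the orientation of \cite{AHR} provides an invertible Thom class in $\pi_{0,-8}\tmf^h$, and hence a unit $u\in\pi_8T$.

\begin{Lemma}\label{tate}\leavevmode
\begin{enumerate}[label=\rm(\arabic*)]
\item The map $T\to(\TMF^{tC_2})^\wedge_2$ is $K(1)$-localization. Hence Borel completion gives an $E_\infty$-map $R\to\LK T$.
\item This map sends $\e$ to an element of $\pi_8T$, which is a unit of $\pi_*T$.
\item With $x=c/\e$, we have $\pi_{8k}T/2=\e^k\F_2[[x]]$ and $\pi_{8k}\LK T/2=\e^k\F_2((x))$. Also $\pi_{8k}\LK T_-/2=c^kx\,\F_2[[x]]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $T_1=\tmf_1(3)^{tC_2}$. The ring $\tmf_1(3)$ has coefficients $\Z_2[a_1,a_3]$ and carries the formal group of $Y^2+a_1XY+a_3Y=X^3$, with coordinate $z=-X/Y$ \cite{LN}. Modulo $2$, the $2$-series is $a_1z^2+a_3z^4+\cdots$. By homogeneity, dividing out by it makes $a_1$ a unit multiple of $a_3z^2$. Thus $\Delta$ becomes a unit multiple of $a_3^4$, and
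\[\pi_*(T_1/2)=\F_2[a_3]((z)),\qquad \pi_*(\TMF_1(3)^{tC_2}/2)=\F_2[a_3^{\pm1}]((z)).\]
These are graded Laurent series rings. Their degree zero parts are $\F_2[[b]]$ and $\F_2((b))$, where $b=a_3z^3$. The second ring is obtained from the first by inverting $v=a_1^4$.

This proves (1) after tensoring with $DA(1)$, because $\tmf\otimes DA(1)\simeq\tmf_1(3)$ \cite{Mat}. The finite complex $DA(1)$ has type $0$, so (1) follows from the thick subcategory theorem.

By \eqref{split}, the map $v\colon\pi_{8k}T/2\to\pi_{8k+8}T/2$ is the inclusion $\prod_{i\le k}\F_2\subset\prod_{i\le k+1}\F_2$. It is also multiplication by $c_4$, whose image in $\LK T$ is $c$. It follows that $\pi_0T/2=\F_2[[c/u]]$, and that $\pi_{8k}\LK T_-/2$ is $v^{k+1}\pi_{-8}T/2$. This proves (3) with $u$ in place of $\e$, so only (2) remains.

The unit $u$ maps to a unit multiple of $z^{-4}$ in $\pi_*T_1/2$. So $c/u$ maps to a unit multiple of $b^4$. Hence an element of $\pi_8\LK T/2$ lies in $\pi_8T/2$ as soon as its image lies in $\pi_8T_1/2$. The same holds integrally. Indeed, we may subtract an element of $\pi_8T$, divide by $2$ and repeat, because $\pi_8T_1/2$ injects into $\pi_8\LK T_1/2$ and all these groups are torsion free and complete.

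For $P=(X,Y)$ of order two, V\'elu's formula \cite{Vel} gives
\[c_4(E/\langle P\rangle)-c_4(E)=240\,(3X^2-a_1Y).\]
So the image of $\e$ in $\pi_8\LK T_1$ is the expansion of $3X^2-a_1Y$ in the coordinate $z$. It has the form $z^{-4}(3+O(z))$ with coefficients in $\Z_2[a_1,a_3]$, and is therefore a unit of $\pi_*T_1$. Thus $\e\in\pi_8T$. It is a unit because $\F_2[[c/u]]\to\F_2[[b]]$ is a local homomorphism.
\end{proof}

\subsection{The ring \texorpdfstring{$F$}{F}}

\begin{Def}
Let $F$ be the connective cover of the pullback of $E_\infty$-rings $T\times_{\LK T}L$, formed using $L\to R\to\LK T$.
\end{Def}

\begin{Prop}\label{F}
The composite $F\to T\to T_+$ is an equivalence, and $F\to L$ is $K(1)$-localization. Also $\pi_{8*}F=\Z_2[c,\e]$.
\end{Prop}

\begin{proof}
We first show that $L\to\LK T_+$ is an equivalence. By \eqref{Lmod2} and Lemma \ref{tate}, on $\pi_{8k}/2$ it is the isomorphism
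\[c^k\F_2[x^{-1}]\longrightarrow c^k\F_2((x))/c^kx\F_2[[x]].\]
So it is an isomorphism on $\pi_{8k}$. Multiplying by $\eta$, the same holds on $\pi_{8k+1}$ and $\pi_{8k+2}$. Its cofiber $C$ therefore has homotopy only in degrees $4$ and $5$ mod $8$. Then $C/(2,\eta)$ has no homotopy in degrees $1$ and $2$. But $C$ is $K(1)$-local, and $S/(2,\eta)$ has a $v_1$-self-map of degree $2$ \cite{DM}. So $C/(2,\eta)=0$, and hence $C=0$.

It follows that the fiber of $T\times_{\LK T}L\to T_+$ is the fiber of $T_-\to\LK T_-$. The latter map is an isomorphism on mod $2$ homotopy in degrees $\ge-8$. Its fiber is $2$-complete, so it has no homotopy in those degrees. This proves the first two claims.

Now $\pi_{8k}F$ is free of rank $k+1$ over $\Z_2$, and it injects into $\pi_{8k}L\subset\Z_2[[q]]$. The elements $c$ and $\e$ lift to $F$ by Lemma \ref{tate}. The series $c^{k-i}\e^i=q^i+\cdots$ for $0\le i\le k$ span a saturated submodule of $\Z_2[[q]]$ of rank $k+1$. So they are a basis of $\pi_{8k}F$.
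\end{proof}

\section{A connective model of \texorpdfstring{$\TMF_{C_2}$}{equivariant TMF}}\label{equivariant}

\begin{Def}
Let $t=\tmf^h\times_{\iota T}\iota F$, as an $E_\infty$-ring in $\mathrm{Sp}^{C_2}$.
\end{Def}

The spectrum $t$ is connective and $2$-complete. Its underlying spectrum is $\tmf$, and $\Phi t=F$. Completing the Tate square of $\TMF_{C_2}$ and using Lemma \ref{tate}(1) gives
\[\TMF_{C_2}\simeq\TMF^h\times_{\iota\LK T}\iota R.\]
So the square defining $F$ provides an $E_\infty$-map $t\to\TMF_{C_2}$. Since $F$ is connective, the map $\tmf\to H\F_2$ also extends to an $E_\infty$-map $t\to H'$.

\subsection{Periodicity}
We will use the two classes in table \ref{classes}.

\begin{table}[ht]
\caption{Two classes in the homotopy of $t$}\label{classes}
\begin{tabular}{llll}
\toprule
Class & $(s,w)$ & Underlying class, up to a unit & Geometric fixed points\\
\midrule
$\tau^8$ & $(0,-8)$ & $1$ & $\e$\\
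$D$ & $(192,96)$ & $\Delta^8$ & $\e^4(c-16\e)^8$\\
\bottomrule
\end{tabular}
\end{table}

\begin{Prop}\label{periodic}
The classes in table \ref{classes} exist. Both map to units of $\TMF_{C_2}$, and $t[D^{-1}]^\wedge_2\to\TMF_{C_2}$ is an equivalence.
\end{Prop}

\begin{proof}
To give a class in $t$ it suffices to give classes in $\tmf^h$ and $F$ that agree in $T$.

The map $\pi_0\tmf^{hC_2}\to\pi_0T$ is onto, because $\tmf_{hC_2}$ is connective. Lift the unit $\e/u$ along it. The lift restricts to an odd element of $\pi_0\tmf$, as one sees by mapping to $\pi_0H\F_2^{tC_2}$. Multiplying it by the Thom class gives a unit of $\tmf^h$ that agrees with $\e$ in $T$. This defines $\tau^8$.

We have the identity $\Delta(q^2)=\e^2(c-16\e)$. Both sides lie in the four-dimensional space of forms of weight $12$ and level $2$, and both are $q^2+O(q^4)$. By Lemma \ref{isogeny}, the class $\Delta^8(\tau^8)^{-12}$ of $\tmf^h$ therefore agrees in $T$ with $\e^4(c-16\e)^8$. This defines $D$. Both classes become units on $\TMF$, and on $R/2$ by \eqref{Lmod2}.

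We check the equivalence mod $2$. On underlying spectra it is clear. On $F/2$, inverting $D$ is the same as inverting $c$ and $\e$.

The self-maps $c$ and $v$ of $F/2$ commute, and they agree on the bottom cell of $F\otimes S/2$. Their difference therefore factors through the top cell by an element of $\pi_9(F/2)$. This element lifts to $\pi_9F$, so the difference has square zero. Hence $(F/2)[c^{-1}]=\LK F/2=L/2$. Inverting $\e$ now inverts $j^{-1}$ and gives $R/2$.
\end{proof}

\subsection{Homology}

\begin{Prop}\label{bredon}
The map $t\to H'$ identifies $H'_{*,*}t$ with $\M'\otimes_{\M_2}Q$.
\end{Prop}

\begin{proof}
Let $Z$ be the cofiber of the unit $S\to t$. Its underlying mod $2$ homology vanishes below degree $8$, and $\Phi Z$ is connective with $H_0(\Phi Z;\F_2)=0$. The fiber of $H'\to H\F_2^h$ is $\iota$ of a sum of copies of $\Sigma^nH\F_2$ with $n\le-2$. Consequently $H'^{\,p,q}(Z)=0$ whenever $p<8$ and $p-q\le2$.

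It follows that $\Sq^1$, $\Sq^2$ and $\Sq^4$ annihilate the class $t\to H'$. So $H'_{*,*}t$ maps into $\M'\otimes_{\M_2}Q$. Realize this summand as a free $H'$-module $G$ that is a retract of $H'\otimes H'$. We must show that $H'\otimes t\to G$ is an equivalence. On underlying spectra this is the computation of $H_*\tmf$ \cite{Mat}.

For geometric fixed points, we first claim that $H_*F\to H_*\Phi H'$ is injective. By Proposition \ref{F}, the comodule primitives of $H_*F$ are one-dimensional in each degree $8i\ge0$ and zero otherwise. The class $\e^i$ maps to $\tau^{8i}\in\pi_*\Phi H'=\F_2[\tau]$, which has nonzero Hurewicz image. So the Hurewicz images of the $\e^i$ span the primitives and have nonzero images. This proves the claim.

Since $\Phi H'$ is a sum of shifts of $H\F_2$, the map $\pi_*\Phi(H'\otimes t)\to\pi_*\Phi G$ is injective as well. The source is $\F_2[\tau]\otimes H_*F$. The target is free over $\F_2[\tau]$ on a basis of $Q$, graded by coweight. The coweights of $\xi_i$ and $\tau_i$ are $2^i-1$ and $2^i$. So this basis has Poincar\'e series
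\[P(H_*\ko;y)\prod_{i\ge3}(1+y^{2^i})=\frac{P(H_*\ko;y)}{1-y^8}.\]
This is the series of $H_*F$, so the map is bijective.
\end{proof}

\section{The motivic spectrum}\label{motivic}

Consider the $t$-structure on $\SH(\R)$ whose connective objects are generated under colimits and extensions by the spheres $S^{2n,n}$, $n\in\Z$. We call these objects \emph{Chow connective}. They are cellular and closed under tensor products. An object is \emph{Chow negative} if it has no homotopy in Chow degrees $\ge0$. Write $Y_{\ge0}\to Y\to Y_{<0}$ for the truncation sequence. The functor $Y\mapsto Y_{\ge0}$ is lax symmetric monoidal.

The spectra $\MGL$ and $H$ are Chow connective, the second by the Hopkins--Morel theorem \cite{Hoy}. By the description of $\M'$, the unit $H\to B_*H'$ identifies $H$ with $(B_*H')_{\ge0}$.

\begin{Def}
Let $m=(B_*t)_{\ge0}$. It is an $E_\infty$-ring with an $E_\infty$-map $m\to H$. The classes $\tau^8$ and $D$ have nonnegative Chow degree, so they lift uniquely to $m$.
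\end{Def}

To compute the homology of $m$ we tensor with $W=\BPGL/(2,v_1,v_2)$.

\begin{Lemma}\label{W}
The spectrum $BW\otimes t$ is a sum of spectra $\Sigma^{2n,n}H'$. The spectrum $B(\BPGL)\otimes t$ has no homotopy in Chow degrees $-1$, $-2$ and $-3$.
\end{Lemma}

\begin{proof}
By \cite[Section 6]{Hoy}, $N=H_{*,*}W$ is the free submodule of $\A$ on the monomials in the $\xi_i$ times square-free monomials in $\tau_0,\tau_1,\tau_2$. So $N/I$ is a Hopf subalgebra of $\A/I$ that surjects onto $\A(2)/I$. By Milnor--Moore it is cofree over $\A(2)/I$ on a bigraded vector space $V$. Comparing Poincar\'e series, $V$ lies in bidegrees $(2n,n)$.

Lift the projection $N/I\to V$ to a linear map $N\to\M_2\otimes V$. The adjoint comodule map $N\to\A(2)\otimes V$ is a map of free modules and an isomorphism mod $I$. It is an isomorphism by Nakayama's lemma for the grading by Chow degree. Hence $Q\otimes_{\M_2}N\cong\A\,\square_{\A(2)}N\cong\A\otimes V$.

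By Proposition \ref{bredon}, $H'\otimes BW\otimes t$ is therefore a free $H'$-module whose homotopy is the cofree comodule on $V$. Projection to $\M'\otimes V$ is realized by a map $BW\otimes t\to\bigoplus_V\Sigma^{2n,n}H'$, which is an $H'$-equivalence. Both sides are connective and killed by $4$. So the map is an equivalence on underlying spectra and on geometric fixed points.

In particular, $BW\otimes t$ has no homotopy in the three stated Chow degrees. In these degrees $v_2$ then acts surjectively on the homotopy of $B(\BPGL/(2,v_1))\otimes t$. By connectivity that homotopy vanishes. The same argument removes $v_1$. It also removes $2$, because $B(\BPGL)\otimes t$ is a retract of the $2$-complete spectrum $B(\MGL)\otimes t$.
\end{proof}

\begin{Prop}\label{homology}
The map $m\to H$ identifies $H_{*,*}m$ with $Q$. The counit $Bm\to t$ is an $H'$-equivalence.
\end{Prop}

\begin{proof}
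The spectrum $\MGL$ is a filtered colimit of finite complexes with cells $S^{2n,n}$, and $\BPGL$ is a retract of $\MGL_{(2)}$. So tensoring with $\BPGL$ preserves Chow negative objects. Also $\MGL$ has no homotopy in negative Chow degrees. The same then holds for $\BPGL\otimes Y$ whenever $Y$ is Chow connective.

Thus $\BPGL\otimes(B_*t)_{<0}$ has the homotopy of $B(\BPGL)\otimes t$ in negative Chow degrees, and no other homotopy. By Lemma \ref{W} it is concentrated in Chow degrees $\le-4$. Coning off $2$, $v_1$ and $v_2$ raises this bound by at most $3$. So $W\otimes(B_*t)_{<0}$ is Chow negative. Since $W\otimes m$ is Chow connective,
\[W\otimes m\simeq\bigl(B_*(BW\otimes t)\bigr)_{\ge0}\simeq\bigoplus_V\Sigma^{2n,n}H.\]
Under this identification the counit $B(W\otimes m)\to BW\otimes t$ is an equivalence.

Now $H$ is a retract of $H\otimes W$ as an $H$-module. So $Bm\to t$ is an $H'$-equivalence, and $H\otimes m$ is a retract of a free $H$-module. The second fact gives
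\[\M'\otimes_{\M_2}H_{*,*}m\cong H'_{*,*}Bm\cong\M'\otimes_{\M_2}Q,\]
compatibly with the maps to $\M'\otimes_{\M_2}\A$. Base change along the ring retraction $\M'\to\M_2$ gives $H_{*,*}m\cong Q$.
\end{proof}

\begin{Lemma}\label{connective}
The spectrum $m$ is connective in the homotopy $t$-structure. The spectrum $B_*t$ is $H$-nilpotent complete.
\end{Lemma}

\begin{proof}
We can build $m$ as a colimit of spectra $m_i\to B_*t$, starting from $0$. At each stage we attach cells to kill the homotopy of the cofiber in Chow degrees $\ge0$. We claim that only cells of coweight $\ge0$ occur. Suppose $2w\le s<w$. Then $s<0$ and $s-w<0$, so $\pi_{s,w}t=0$. Inductively $\pi_{s-1,w}m_i=0$ by Morel's connectivity theorem. So the cofiber has no homotopy in bidegree $(s,w)$, as claimed.

For the second statement, it suffices by the projection formula to show that $t$ is $H'$-nilpotent complete. The stages of its Adams tower are connective. Hence homotopy orbits, and therefore $\Phi$, commute with the limit. The underlying spectrum and the geometric fixed points of $H'$ are connective rings with $\pi_0=\F_2$. Those of $t$ are connective and $2$-complete. So the claim follows from \cite[Theorem 6.6]{Bou}.
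\end{proof}

\begin{Def}
Let $\mmf$ be the $H$-nilpotent completion of $m$.
\end{Def}

By Lemma \ref{connective} and \cite{Man} (see also \cite[Theorem 2.3]{BO}), $\mmf$ is the $(2,\eta)$-completion of $m$. So $H\otimes\mmf\simeq H\otimes m$. This is a cellular $H$-module with free homotopy $Q$, and hence $\mmf$ has cohomology $\A//\A(2)$. The lemma also extends $m\to B_*t$ to an $E_\infty$-map $\mmf\to B_*t$.

\section{Comparison with equivariant cohomology}\label{realization}

Let $X$ be a smooth real variety of dimension $d$. Let $K$ be the cofiber of $H\to B_*H'$. Recall that $K^{p,q}(X)$ has Chow degree $2q-p$.

\begin{Lemma}\label{K}
The groups $K^{*,*}(X)$ are concentrated in Chow degrees $\le d-2$. For $X=\Spec\R$ they are concentrated in Chow degrees $\le-4$.
\end{Lemma}

\begin{proof}
The second claim restates the description of $\M'$. The Beilinson--Lichtenbaum theorem, in the form \cite[Theorem 4.18]{HO}, gives $K^{p,q}(X)=0$ for $p\le q$. So it suffices to show that $K^{*,q}(X)=0$ for $q\ge d$.

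The spectrum $B_*H\F_2^h$ represents mod $2$ \'etale cohomology. Let $K_1$ and $K_2$ be the cofibers of the maps to it from $H$ and from $B_*H'$. Then $K$ is the fiber of $K_1\to K_2$. The class $\rho$ acts invertibly on $K_2$, and $K[\rho^{-1}]=0$ by Bachmann's theorem. Hence $K_2=K_1[\rho^{-1}]$.

Let $\pi$ be the map from the \'etale to the Zariski site. By Beilinson--Lichtenbaum, $K_1^{*,q}(X)$ is the hypercohomology of $\tau_{>q}R\pi_*\F_2$. Multiplication by $\rho$ is an isomorphism $R^i\pi_*\F_2\to R^{i+1}\pi_*\F_2$ for $i>d$. This follows from the exact sequence of the double cover $X_\C\to X$, because an affine complex variety of dimension $d$ has no cohomology above degree $d$. So $K_1^{*,q}(X)\cong K_2^{*,q}(X)$ for $q\ge d$.
\end{proof}

\begin{Lemma}\label{ext}
If an $\A(2)$-comodule $N$ is concentrated in Chow degrees $\le n$, then so is $\Ext_{\A(2)}(\M_2,N)$. Here Ext is graded by stem and weight.
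\end{Lemma}

\begin{proof}
Both $\rho$ and $\tau$ raise Chow degree, so every element of $N$ is killed by a power of $I$. The submodules killed by $I^r$ are subcomodules, since $I$ is invariant and $\A(2)$ is flat. Their successive quotients are comodules over the connected Hopf algebra $\A(2)/I$. So $N$ is a filtered colimit of iterated extensions of copies of $\F_2$ in Chow degrees $\le n$.

It remains to see that $\Ext_{\A(2)/I}(\F_2,\F_2)$ lies in Chow degrees $\le0$. This Hopf algebra is an extension of $\Lambda(\tau_0,\tau_1,\tau_2)$ by $\F_2[\xi_1,\xi_2]/(\xi_1^4,\xi_2^2)$. The cohomology of the first lies in Chow degree $0$. The group $\Ext^f$ of the second lies in Chow degree $-f$. Apply the Cartan--Eilenberg spectral sequence.
\end{proof}

\begin{Th}\label{comparison}
Let $\widehat C$ be the cofiber of $\mmf\to B_*t$. Then $\widehat C^{*,*}(X)$ is concentrated in Chow degrees $\le d-2$, and in Chow degrees $\le-4$ if $X=\Spec\R$. In particular,
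\[(\mmf)^{p,q}(X)\longrightarrow t^{(p-q)+q\sigma}(X(\C))\]
is an isomorphism for $p\le2q-d+1$, and $\pi_{s,w}\mmf\cong\pi_{s,w}t$ for $s-2w\ge-3$.
\end{Th}

\begin{proof}
Let $C$ be the cofiber of $m\to B_*t$. Then $\widehat C$ is its $H$-nilpotent completion. By Proposition \ref{homology}, $m\otimes B_*S\simeq B_*Bm\to B_*t$ is an $H$-equivalence. So $C$ is $H$-equivalent to $m\otimes C_0$, where $C_0$ is the cofiber of the unit of $B_*S$. Note that $H\otimes C_0=K$.

The spectrum $\Sigma^\infty X_+$ has a dual $X^\vee$, and $\widehat C\otimes X^\vee$ is the completion of $C\otimes X^\vee$. The homology of the latter is $Q\otimes_{\M_2}K^{-*,-*}(X)$. By change of rings, its Adams spectral sequence has
\[E_2=\Ext_{\A(2)}\bigl(\M_2,K^{-*,-*}(X)\bigr).\]
By Lemmas \ref{K} and \ref{ext}, this vanishes above the stated Chow degree. In those degrees the transition maps of the Adams tower are zero on homotopy. So both $\lim$ and $\lim^1$ vanish there.
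\end{proof}

\begin{Prop}\label{betti}
The map $B(\mmf)\to t$ is an equivalence after $2$-completion.
\end{Prop}

\begin{proof}
The realization of $\eta$ is nilpotent on underlying spectra, and it is $\pm2$ on geometric fixed points. So $B$ takes $(2,\eta)$-equivalences to mod $2$ equivalences, and we may replace $\mmf$ by $m$.

The map $\Phi Bm\to F$ is a mod $2$ homology equivalence by Proposition \ref{homology}. Both sides are connective, by Lemma \ref{connective}. So it is a mod $2$ equivalence.

For a cellular $\C$-motivic spectrum $Y$, the group $\pi_s$ of the realization of $Y/2$ is the colimit of the groups $\pi_{s,w}(Y/2)$ along $\tau$ \cite{DI,BS}. Apply this to the base change of $m/\eta$. By Theorem \ref{comparison} for $X=\Spec\C$, realization identifies these groups with $\pi_s(\tmf/(2,\eta))$ for $w\ll0$. So the underlying map of $Bm\to t$ is an equivalence mod $(2,\eta)$, and hence mod $2$.
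\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{real} and of Corollary \ref{groups}]
We computed the cohomology of $\mmf$ in section \ref{motivic}. Propositions \ref{betti} and \ref{periodic} give Theorem \ref{main}(1).

The functor $B_*$ commutes with inverting $D$ and with $2$-completion. So the cofiber of $\MMF\to B_*\TMF_{C_2}$ is $\widehat C[D^{-1}]^\wedge_2$. Inverting $D$ preserves the bounds of Theorem \ref{comparison}, because $D$ has Chow degree $0$. Completion raises them by at most $1$. This gives Theorem \ref{main}(2).

The corollary follows, using that $\tau^8$ is a unit of $\TMF_{C_2}$ and that $\TMF^{C_2}$ has the stated decomposition \cite[Theorem 1.1]{Chu}.

Theorem \ref{real} follows from Propositions \ref{betti}, \ref{F} and \ref{periodic}. The class $\tau^8$ has odd underlying degree, so it maps to $\tau^8\in\M_2$.
\end{proof}

\section{The cofiber of \texorpdfstring{$\tau^8$}{tau8}}\label{last}

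\begin{Lemma}\label{cusp}
We have $F/\e\simeq\ko$ and $t/\tau^8\simeq\iota\ko$.
\end{Lemma}

\begin{proof}
Consider the map $\ko\oplus\Sigma^8F\to F$ given by the bottom summand and by multiplication with $\e$. We saw in the proof of Proposition \ref{bredon} that the powers of $\e$ span the primitives of $H_*F$. So this map is injective on primitives, and hence on homology. Both sides have the same Poincar\'e series, and both are connective and $2$-complete. So it is an equivalence, which gives $F/\e\simeq\ko$.

The underlying spectrum of $t/\tau^8$ is zero. Therefore $t/\tau^8\simeq\iota(F/\e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cofiber}]
The real realization is identified by Proposition \ref{betti} and Lemma \ref{cusp}.

For (1), the cofiber of $\mmf/\tau^8\to B_*\iota\ko$ is $\widehat C/\tau^8$. Its group $\pi_{s,w}$ lies between $\pi_{s,w}\widehat C$ and $\pi_{s-1,w+8}\widehat C$ in an exact sequence. By Theorem \ref{comparison}, both vanish when $s-2w\ge14$. Finally, $\pi_{s,w}\iota\ko=\pi_{s-w}\ko$.

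For (2), write $\Lambda=\mmf/\tau^8$. Its real realization is not $K(1)$-acyclic, since $\ko$ is not. Real realization preserves colimits, and it takes modules over the constant spectrum $H\Z$ to $H\Z$-modules. These are $K(1)$-acyclic. This proves the first claim.

Suppose that $\Lambda$ is an $E_1$-ring with a $\Z$-linear category of modules. By Bachmann's theorem, the real realization of $\Lambda$ is the colimit of the spectra of $\Lambda$-module maps $\Sigma^{-n,-n}\Lambda\to\Lambda$ along precomposition with $\rho$. This is a diagram of $H\Z$-modules. Its colimit is then $K(1)$-acyclic, a contradiction.
\end{proof}

\end{document}
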